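\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ve}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\Y}{\mathbf{Y}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Einstein-Euler Equations for Polytropic and Neutron Stars]
{Global Solutions of the Einstein-Euler Equations\\ for Polytropic and Neutron Stars\\ with Large Initial Data of Spherical Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Cauchy problem for relativistic stars governed by the spherically symmetric Einstein-Euler equations with a nonlinear pressure law. The laws considered are polytropic near the vacuum, genuinely nonlinear, and uniformly causal. They include the neutron gas of Oppenheimer and Volkoff and the relativistic polytropes with exponent in $(1,2)$. We prove that all initial data of finite ADM mass without trapped or marginally trapped spheres give rise to an entropy solution for all Schwarzschild time. The center is included, vacuum is allowed, and neither the density nor the Lorentz factor needs to be bounded. The main tools are a positivity property of the entropy kernel and a compensated compactness theorem for relativistic flows of finite energy. We also show that the approximate solutions lose no mass to a point mass at the center, to thin shells, or to matter moving at the speed of light.
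\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the existence, for all time, of spherically symmetric solutions of the Einstein-Euler equations (EEEs) with large initial data. EEEs describe a self-gravitating perfect fluid in general relativity. In units where the speed of light and $4\pi$ times the gravitational constant equal one, they read
\begin{equation}\label{EE}
{\rm Ric}(\mathbf g)-\tfrac12R(\mathbf g)\,\mathbf g=2\mathbf T,\qquad
\mathbf T=(\rho+p)\,\mathbf u\otimes\mathbf u+p\,\mathbf g .
\end{equation}
Here $\mathbf g$ is the spacetime metric, $\rho$ the energy density, $p$ the pressure, and $\mathbf u$ the four-velocity. The fluid is barotropic. We parametrize its states by the particle density $n\ge0$:
\[
p=p(n),\qquad \rho=n\Big(1+\int_0^n\frac{p(y)}{y^2}\dd y\Big),\qquad c^2=\frac{{\rm d}p}{{\rm d}\rho},
\]
where $c$ is the sound speed. The two classical models of a relativistic star are the polytrope
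\begin{equation}\label{poly}
p=\kappa n^\gamma,\qquad \rho=n+\frac{\kappa}{\gamma-1}n^\gamma,\qquad \kappa>0,\quad 1<\gamma<2,
\end{equation}
and the degenerate neutron gas of Oppenheimer-Volkoff \cite{OV}, given after scaling by
\begin{equation}\label{fermi}
p=\int_0^{n^{1/3}}\frac{y^4}{\sqrt{1+y^2}}\dd y,\qquad \rho=3\int_0^{n^{1/3}}y^2\sqrt{1+y^2}\dd y.
\end{equation}

In Schwarzschild coordinates, a spherically symmetric solution has the form
\[
\mathbf g=-AN^2{\rm d}t^2+A^{-1}{\rm d}r^2+r^2{\rm d}\Omega^2,\quad A=1-\frac{2m}{r},\quad
\mathbf u=\frac{\cosh\chi}{N\sqrt A}\,\partial_t+\sqrt A\sinh\chi\,\partial_r ,
\]
where $\chi$ is the rapidity. The energy, momentum, and stress measured by the observers at rest are
\[
E=\rho\cosh^2\chi+p\sinh^2\chi,\quad J=(\rho+p)\sinh\chi\cosh\chi,\quad S=\rho\sinh^2\chi+p\cosh^2\chi .
\]
System \eqref{EE} then consists of the four equations
\begin{align}
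&m_r=r^2E,\qquad m_t=-r^2ANJ,\qquad AN_r=rN(E+S),\label{E123}\\
&\big(\sqrt A(\sqrt AN)_r\big)_r+\Big(\frac{A_t}{2A^2N}\Big)_t+\frac{(AN)_r}{r}=2Np.\label{E4}
\end{align}
We require $m=0$ at the center and $N\to1$ at infinity, so that
\begin{equation}\label{mN}
m=\int_0^ry^2E\dd y,\qquad N=\exp\Big(-\int_r^\infty\frac{y(E+S)}{A}\dd y\Big).
\end{equation}
With $U=(E,J)$ and $F(U)=(J,S)$, the Euler equations ${\rm div}\,\mathbf T=0$ become
\begin{equation}\label{Eu}
(r^2U)_t+\big(r^2ANF(U)\big)_r=(0,G),\qquad G:=N\big(2rAp-m(\rho-p)-2r^3\rho p\big),
\end{equation}
and we prescribe the Cauchy data
\begin{equation}\label{data}
U|_{t=0}=U_0=(E_0,J_0).
\end{equation}
Substituting \eqref{E123} into \eqref{E4} shows that, given \eqref{E123}, equation \eqref{E4} is equivalent to
\begin{equation}\label{E4'}
\Big(\frac{r^2J}{A}\Big)_t+(r^2NS)_r=N\Big(2rp-\frac{m(E+S)}{A}\Big).
\end{equation}

This is the basic model of relativistic stellar collapse, and it has been computed numerically since May-White \cite{MW}. Smooth solutions with a vacuum boundary were constructed on finite time intervals by Rendall \cite{Re} and Makino \cite{Ma}. Smoothness cannot be expected to persist, since shocks form, and Guo-Had\v zi\'c-Jang \cite{GHJ} showed for linear pressure laws that smooth data can even produce a naked singularity at the center. A global theory has therefore to be a theory of weak solutions. For the scalar field, which has no shocks, global generalized solutions were obtained by Christodoulou \cite{Ch}.

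Much of the work on weak solutions of EEEs concerns the linear law $p=c^2\rho$ with constant $c$. For this law, the total variation of large solutions in flat spacetime can be controlled, as was found by Smoller-Temple \cite{ST}. On this basis, Groah-Temple \cite{GT} constructed spherically symmetric solutions of bounded variation, locally in time and away from the center, and Burtscher-LeFloch \cite{BL} followed a class of such solutions until trapped spheres form. For spacetimes with Gowdy or torus symmetry, which have compact slices and no center, we refer to LeFloch-Rendall \cite{LR} and to the finite-energy theory of Le Floch-LeFloch \cite{LL1,LL2,LL3}, which exploits the div-curl structure of the quadratic terms in the field equations. The linear law, however, admits no static star of finite radius, and the variation estimate of \cite{ST} is not available for \eqref{poly} or \eqref{fermi}.

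For the relativistic Euler equations in flat spacetime, compensated compactness was applied by LeFloch-Yamazaki \cite{LY} to the linear law and by Chen-Schrecker \cite{CS} to general pressure laws. Both theories are for planar flows whose density and Lorentz factor are bounded. Such bounds are not to be expected when waves focus at the center. In the Newtonian case, this obstacle has been overcome by the finite-energy method of LeFloch-Westdickenberg \cite{LW} and Chen-Perepelitsa \cite{CP}. In particular, Chen-He-Wang-Yuan \cite{CHWY} obtained global spherically symmetric solutions of the Euler-Poisson equations for polytropic stars, and Chen-Huang-Li-Wang-Wang \cite{CHLWW} treated general pressure laws.

The works above leave open the global existence problem for relativistic stars such as \eqref{poly} and \eqref{fermi}. Our purpose is to solve it for all data of finite mass with $2m<r$. We take our strategy from \cite{CHWY}. One solves a problem from which the center and the far field have been cut off, gains integrability away from the center from cancellations in the entropy fluxes, passes to the limit by compensated compactness without uniform pointwise bounds, and recovers the center at the end. Each of these steps meets a new difficulty in general relativity.

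\begin{enumerate}
\item[(i)] The Navier-Stokes approximation of \cite{CHWY} and its boundary conditions do not carry over to \eqref{Eu}. We instead freeze the evolution near $r=0$ and $r=\infty$, so that no boundary condition is needed. The frozen problem has global bounded solutions, because its quadratic source has a sign once the entropies are weighted by suitable powers of $A$; see Lemma \ref{lem:sup}.

\item[(ii)] The gravitational sources are quadratic in quantities that are only integrable. They occur, however, in determinants such as $ES-J^2=\rho p$, in which the leading powers of the Lorentz factor cancel. These determinants can be estimated by means of a primitive of the momentum, in the way the density is estimated in \cite{CHWY}; see Lemma \ref{lem:int}, and compare \cite{LL1,Se}.

\item[(iii)] The entropies are not explicit, they are not known to be bounded in $L^2$, and $N$ may oscillate in time. We write the entropy equation as a telegraph system in the sense of Kac \cite{Ka}, whose switching rate is positive exactly when the system is genuinely nonlinear. This gives bounds for the entropies and their Hessians on the whole state space, and leads to the compactness result in Theorem \ref{thm:cc}.

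\item[(iv)] Compensated compactness detects neither concentrations of $E$ nor the states $E=|J|>0$, which represent matter moving at the speed of light. We exclude both by approximating $E\pm J$ by concave entropies that vanish on these states. The argument closes at the center because the field equations give $\int_0^\infty rNE\dd r\le1$, a bound familiar from the Einstein-Vlasov system \cite{An}.
\end{enumerate}

The rest of the paper is arranged as follows. In \S2, we define entropy solutions and state the main theorems. In \S3, we analyze the entropies. In \S4, we construct the approximate solutions and prove the uniform estimates. The compactness theorem is proved in \S5, and the main theorems in \S6. Appendix A contains the high-frequency expansion of the entropy kernel.

We write $\R^2_+=[0,\infty)\times(0,\infty)$ and $(x_0,x_1)\wedge(y_0,y_1)=x_0y_1-x_1y_0$. All constants may depend on the pressure law.

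\section{Mathematical Problem and Main Theorems}

We make the following assumptions on the pressure law.
\begin{enumerate}
\item[(P1)] $p(n)=n^\gamma\Pi(n^{\gamma-1})$ with $\gamma\in(1,3)$, $\Pi\in C^\infty([0,\infty))$, and $\Pi(0)>0$.
\item[(P2)] For $n>0$, we have $0<c\le c_1<1$ and $\dfrac nc\dfrac{{\rm d}c}{{\rm d}n}+1-c^2>0$.
\item[(P3)] For $n\ge1$, we have $c\ge c_0>0$ and $|(n\partial_n)^kc|\le C$ for $k=1,2,3$.
\end{enumerate}
Condition (P2) expresses hyperbolicity, causality, and genuine nonlinearity. For \eqref{poly} and \eqref{fermi}, one has $c^2=\frac{(\gamma-1)y}{1+y}$ with $y=\frac{\kappa\gamma}{\gamma-1}n^{\gamma-1}$, and $c^2=\frac{y}{3(1+y)}$ with $y=n^{2/3}$, respectively. Both laws satisfy (P1)--(P3), the second with $\gamma=\frac53$.

Let $\C=\{(E,J):E\ge|J|\}$. Given $U\in\C$, the density is the unique root $\rho\in[0,E]$ of $(E-\rho)(E+p)=J^2$. It is continuous on $\C$ and vanishes exactly on $\partial\C$. The map $(\rho,\chi)\mapsto U$ is a diffeomorphism from $(0,\infty)\times\R$ onto the interior $\C^\circ$. The physical states, including the vacuum, form the set $\C_*=\C^\circ\cup\{0\}$. Since $p\le c_1^2\rho$, we have
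\begin{equation}\label{alg}
E-S=\rho-p,\quad ES-J^2=\rho p,\quad 0\le S\le E,\quad |J\pm S|\le E\pm J,\quad \rho\le C(E\pm J).
\end{equation}

We assume that $U_0:(0,\infty)\to\C_*$ is measurable, has finite ADM mass, and has no trapped or marginally trapped sphere:
\begin{equation}\label{hyp}
M:=\int_0^\infty r^2E_0\dd r<\infty,\qquad A_0(r):=1-\frac2r\int_0^ry^2E_0\dd y>0\quad\text{for all }r>0.
\end{equation}
The second condition is necessary for the data to be expressible in Schwarzschild coordinates.

\begin{definition}\label{def:sol}
A measurable function $U:\R^2_+\to\C$, with $(m,A,N)$ given by \eqref{mN}, is a global finite-energy entropy solution of EEEs with data \eqref{data} if it has the following properties.
\begin{enumerate}
\item[(i)] $U\in\C_*$ a.e., the map $t\mapsto U(t)$ is weakly continuous in $L^1((0,\infty);r^2{\rm d}r)$, $U(0)=U_0$, and $A>0$ on $\R^2_+$.
\item[(ii)] The Einstein equations \eqref{E123}--\eqref{E4} hold in the sense of distributions for $t,r>0$.
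\item[(iii)] $G\in L^1((0,T)\times(0,\infty))$ for all $T$. For every $\zeta\in C^1_c([0,\infty)^2)$, which need not vanish at $r=0$,
\begin{equation}\label{weak}
\iint\big\{r^2U\zeta_t+r^2ANF(U)\zeta_r+(0,G)\zeta\big\}\dd r\dd t+\int r^2U_0\,\zeta(0,r)\dd r=0 .
\end{equation}
\item[(iv)] The entropy inequality ${\rm div}(n\mathbf u)\ge0$ holds: for every nonnegative $\zeta\in C_c^1(\R^2_+)$,
\begin{equation}\label{ent}
\iint\frac{r^2n}{\sqrt A}\big(\zeta_t\cosh\chi+AN\zeta_r\sinh\chi\big)\dd r\dd t+\int\frac{r^2n\cosh\chi}{\sqrt A}\,\zeta\Big|_{t=0}\dd r\le0 .
\end{equation}
\end{enumerate}
\end{definition}

By (i), $m$ and $A$ are continuous, and $N\le1$ is locally bounded below and locally absolutely continuous in $r$. Hence all terms in (ii) are well defined.

\begin{theorem}[Main Theorem I: Global existence for relativistic stars]\label{thm:1}
Assume {\rm(P1)--(P3)} and \eqref{hyp}. Then there is a global finite-energy entropy solution in the sense of Definition {\rm\ref{def:sol}}, with the following properties.
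\begin{enumerate}
\item[\rm(a)] For all $t\ge0$ and $r>0$,
\begin{equation}\label{Alow}
\int_0^\infty y^2E(t,y)\dd y=M,\qquad A(t,r)\ge e^{-t/r}\min_{r\le y\le r+t}A_0(y).
\end{equation}
\item[\rm(b)] $\mathcal N(t):=\int_0^\infty r^2A^{-1/2}n\cosh\chi\dd r$ satisfies $\mathcal N(t)\ge\mathcal N(0)$ for a.e. $t$. In particular, a star with positive binding energy, $\mathcal N(0)>M$, never disperses:
\[
\sup_{r>0}\frac{2m(t,r)}r\ge1-\Big(\frac M{\mathcal N(0)}\Big)^2\qquad\text{for a.e. }t>0 .
\]
\item[\rm(c)] If $\rho$ and $\chi$ are initially bounded on $[r_1,r_2]\subset(0,\infty)$, then they are bounded on $\{r_1+t<r<r_2-t\}$. Here $\chi:=0$ in the vacuum.
\end{enumerate}
\end{theorem}

\begin{remark}
In contrast with the Newtonian theorem of \cite{CHWY}, there is no critical mass, and $\gamma$ may be arbitrarily close to $1$. The solution is global in the Schwarzschild time $t$, the proper time of observers at infinity. This is compatible with collapse to a black hole, whose trapped region these coordinates do not enter. We do not claim uniqueness, regularity of the metric at $r=0$, or geodesic completeness.
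\end{remark}

\begin{remark}
The Einstein equations force the conservation of energy and momentum across shocks. As usual for a barotropic relativistic fluid, $n\mathbf u$ then serves as the entropy current. In the formal Newtonian limit, $M-\mathcal N$ becomes the total energy, so that (b) corresponds to the energy inequality of \cite{CHWY}.
\end{remark}

To describe the approximate solutions, we introduce
\begin{equation}\label{Z}
\phi=\int_0^n\frac{c(y)}{y}\dd y,\qquad Z=Z_0\frac{cn^2}{\rho+p},\qquad
\sigma=\frac{Z'}{2Z}=\frac1{2c}\Big(\frac nc\frac{{\rm d}c}{{\rm d}n}+1-c^2\Big)>0 .
\end{equation}
A prime on a function of the state denotes $\partial_\phi$, and the constant $Z_0>0$ is fixed in \eqref{vac}. We use $(\phi,\chi)\in(0,\infty)\times\R$ as coordinates on $\C^\circ$ and define the compact sets
\[
\C_L=\{\phi+|\chi|\le L\}\cup\{0\}\qquad\text{for }L>0 .
\]
For $\beta\in\mathbb C$, let $(u_\beta,v_\beta)(\phi)$ solve
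\begin{equation}\label{uv}
u_\beta'=\beta v_\beta,\qquad (Zv_\beta)'=\beta Zu_\beta,\qquad (u_\beta,v_\beta)(0)=(1,0).
\end{equation}
With $\e_0=(\cosh\chi,\sinh\chi)$ and $\e_1=(\sinh\chi,\cosh\chi)$, set
\begin{equation}\label{X}
X_\beta=(\eta_\beta,q_\beta)=f_\beta\e_0+g_\beta\e_1,\qquad f_\beta=ne^{\beta\chi}u_\beta,\quad g_\beta=cne^{\beta\chi}v_\beta
\end{equation}
on $\C^\circ$, and $X_\beta=0$ on $\partial\C$. We show in \S3 that these are entropy pairs, that is, $\nabla q_\beta=\nabla\eta_\beta\nabla F$, and that
\begin{equation}\label{X01}
X_0=n\e_0,\qquad X_{\pm1}=e^{\pm\chi}(\rho\e_0\pm p\e_1)=(E\pm J,\,J\pm S)\qquad\text{on }\C_* .
\end{equation}
Let $\mathscr E$ be the real span of the real and imaginary parts of the pairs $X_\beta$.

For $j\ge2$, choose $\theta=\theta_j\in C^\infty(\R;[0,1])$ that is positive exactly on $I_j=(\frac1{2j},2j)$ and equals $1$ on $[\frac1j,j]$. The approximate problem is
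\begin{equation}\label{app}
(r^2U)_t+\big(r^2hF(U)\big)_r=(0,\theta G),\qquad h:=\theta AN,
\end{equation}
coupled with \eqref{mN}. Its initial value is $U_0^j(r)=U_0(r)$ if $r\in[\frac1j,j]$ and $U_0(r)\in\C_j$, and $U_0^j(r)=0$ otherwise. Smooth solutions of \eqref{app} satisfy
\[
(r^2\eta)_t+(r^2hq)_r=\Sigma[\eta]:=(r^2h)_r\,(q-\nabla\eta\cdot F)+\theta G\,\partial_J\eta .
\]
We set $\Sigma[\eta]=0$ in the vacuum.

\begin{definition}\label{def:app}
An approximate solution on $[0,T]$ is a function $U$, weakly continuous in $t$, that takes values in some $\C_L$, vanishes for $r\notin I_j$, has $A>0$, and satisfies
\begin{equation}\label{appent}
\Big[\int r^2\eta\,\zeta\dd r\Big]_0^t\le\int_0^t\!\!\int\big(r^2\eta\,\zeta_t+r^2hq\,\zeta_r+\Sigma[\eta]\zeta\big)\dd r\dd t
\end{equation}
for all $t\in[0,T]$, all Lipschitz $\zeta\ge0$, and all $(\eta,q)\in\mathscr E$ with $\eta$ convex on $\C^\circ$.
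\end{definition}

By \eqref{X01}, condition \eqref{appent} contains the weak form of \eqref{app}.

\begin{theorem}[Main Theorem II: Existence and convergence of approximate solutions]\label{thm:2}
Assume {\rm(P1)--(P3)} and \eqref{hyp}.

\smallskip\noindent
{\bf Part I (Existence and uniform estimates).} For each $j$, there is an approximate solution $U^j$ with data $U_0^j$, defined for all $t\ge0$. Given $T>0$ and $0<d<D$, for all large $j$,
\begin{equation}\label{high}
\int_0^T\!\!\int_d^D\big(\rho p+np\cosh\chi\big)(U^j)\dd r\dd t\le C(d,D,T,U_0).
\end{equation}
Moreover, for each $\xi\in\R$,
\begin{equation}\label{meas}
\partial_t\eta_{i\xi}(U^j)+\partial_r\big(h^jq_{i\xi}(U^j)\big)\quad\text{is a bounded sequence of measures}
\end{equation}
on $(0,T)\times(d,D)$.

\smallskip\noindent
{\bf Part II (Convergence).} A subsequence of $U^j$ converges strongly in $L^1((0,T)\times(0,\infty);r^2{\rm d}r{\rm d}t)$ for every $T$. The limit is a global finite-energy entropy solution with properties {\rm(a)--(c)} of Theorem {\rm\ref{thm:1}}.
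\end{theorem}

Theorem \ref{thm:1} is contained in Theorem \ref{thm:2}.

\section{Analysis of the Entropy Pairs}

We first record some consequences of (P1)--(P3). We have $cn'=n$, $c\rho'=\rho+p$, and $p'=c(\rho+p)$. By (P1), $c$ and $\phi$ are smooth odd functions of $n^{(\gamma-1)/2}$ near $0$, with positive derivatives. Hence, for a suitable $Z_0$,
\begin{equation}\label{vac}
a:=\frac{\gamma+1}{2(\gamma-1)}>1,\qquad Z=\phi^{2a}B(\phi),\qquad\sigma=\frac a\phi+\sigma_1(\phi),
\end{equation}
where $B$ is smooth and even, $B(0)=1$, and $\sigma_1$ is smooth and odd. Also, $c\simeq\phi$ and $n\simeq\phi^{2a-1}$ for $\phi\le1$. Since $(\log(Z/c))'=c^{-1}-c$, conditions (P2)--(P3) give
\begin{equation}\label{large}
\sigma+|\sigma'|+|\sigma''|\le C,\qquad Z\ge C^{-1}e^{\phi/C},\qquad\rho\le Cp\qquad\text{for }\phi\ge1 .
\end{equation}
Finally, $n/\rho$ decreases from $1$ to $0$, because $(\log(\rho/n))'=p/(c\rho)$.

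\begin{lemma}[Positivity of the kernel]\label{lem:K}
Problem \eqref{uv} has a unique solution. For each $\phi>0$, there is a probability measure $K_\phi$ on $[-\phi,\phi]$ such that
\begin{equation}\label{K}
(u_\beta\pm v_\beta)(\phi)=\int e^{\pm\beta x}K_\phi({\rm d}x)\qquad\text{for all }\beta\in\mathbb C .
\end{equation}
\end{lemma}

\begin{proof}
For $\delta\ge0$, the problem with data $(1,0)$ at $\phi=\delta$ is equivalent to
\[
u(\phi)=1+\beta\int_\delta^\phi v(y)\dd y,\qquad v(\phi)=\beta\int_\delta^\phi\frac{Z(y)}{Z(\phi)}u(y)\dd y .
\]
Since $Z$ is increasing, the kernels are bounded by $1$. Thus there is a unique solution, and it is continuous in $\delta\ge0$. The functions $P_\pm=\sqrt Z(u\pm v)$ satisfy $P_\pm'=\pm\beta P_\pm+\sigma P_\mp$, so that
\begin{equation}\label{duh}
P_\pm(\phi)=e^{\pm\beta(\phi-\delta)}P_\pm(\delta)+\int_\delta^\phi e^{\pm\beta(\phi-y)}\sigma(y)P_\mp(y)\dd y .
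\end{equation}
For $\delta>0$, iterating \eqref{duh} represents $u+v$ in the form \eqref{K} with a nonnegative measure on $[-\phi,\phi]$, because $\sigma>0$. Taking $\beta=0$ shows that its mass is $1$. Now let $\delta\to0$. The formula for $u-v$ follows on replacing $\beta$ by $-\beta$.
\end{proof}

The solutions of \eqref{uv} for $\beta=0$ and $\beta=\pm1$ are $(1,0)$ and $(\frac\rho n,\pm\frac p{cn})$. This proves \eqref{X01}.

\begin{lemma}[Convexity]\label{lem:hess}
Each $X_\beta$ is an entropy pair on $\C^\circ$. With the dual basis $\e^0=(\cosh\chi,-\sinh\chi)$, $\e^1=(-\sinh\chi,\cosh\chi)$,
\begin{align}
(\rho+p)\nabla\eta_\beta&=(f_\beta+\beta g_\beta)\,\e^0+(g_\beta+\beta f_\beta)\,\e^1,\label{grad}\\
\nabla^2\eta_\beta({\rm d}U,{\rm d}U)&=\frac{\beta^2-1}2\,ne^{\beta\chi}\sum_\pm(u_\beta\pm v_\beta)(\cosh\chi\pm c\sinh\chi)({\rm d}\phi\pm{\rm d}\chi)^2.\label{hess}
\end{align}
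In particular, for real $\beta$, $\eta_\beta$ is strictly concave if $|\beta|<1$ and convex if $|\beta|\ge1$. For $\xi\in\R$,
\begin{equation}\label{dom}
|f_{i\xi}|,|g_{i\xi}|\le n,\qquad|\eta_{i\xi}|\le\eta_0,\qquad
|\nabla^2\eta_{i\xi}({\rm d}U,{\rm d}U)|\le-(1+\xi^2)\nabla^2\eta_0({\rm d}U,{\rm d}U).
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $\beta$. Equations \eqref{uv} say that $cf'=f+\beta g$ and $g'=c(g+\beta f)$. The symmetric matrix $\mathbb T=\rho\,\e_0\otimes\e_0+p\,\e_1\otimes\e_1$ has rows $U$ and $F(U)$, and
\[
{\rm d}\mathbb T=(\rho+p)\big\{(c^{-1}\e_0\otimes\e_0+c\,\e_1\otimes\e_1)\dd\phi+(\e_0\otimes\e_1+\e_1\otimes\e_0)\dd\chi\big\}.
\]
Let $(\rho+p)V$ be the right-hand side of \eqref{grad}. Then ${\rm d}X=({\rm d}\mathbb T)V$. Hence $X$ is an entropy pair and $\nabla\eta=V$. Since $(\rho+p)'=(c+c^{-1})(\rho+p)$, a second differentiation gives
\[
(\rho+p)\dd V=(\beta^2-1)\big\{(cf\dd\phi+g\dd\chi)\,\e^0+(c^{-1}g\dd\phi+f\dd\chi)\,\e^1\big\}.
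\]
Forming ${\rm d}U\cdot{\rm d}V$ yields \eqref{hess}. By \eqref{K}, $u_\beta\pm v_\beta>0$ for real $\beta$, and $|u_{i\xi}\pm v_{i\xi}|\le1$. The remaining assertions follow.
\end{proof}

\begin{lemma}[Real exponents]\label{lem:real}
The following statements hold on $\C^\circ$ for $\beta\in\R$.
\begin{enumerate}
\item[\rm(i)] $|g_\beta|\le cf_\beta$, $|q_\beta|\le\eta_\beta$, and $f_\beta\cosh\chi\le C\eta_\beta$.
\item[\rm(ii)] $g_\beta$ has the sign of $\beta$. Moreover, $\rho|g_\beta|\le pf_\beta$ for $|\beta|\le1$, and $\rho|g_\beta|\ge pf_\beta$ for $|\beta|\ge1$.
\item[\rm(iii)] $\eta_0\le\sqrt{\rho E}$ and $\eta_0\le\lambda(E)E$, where $\lambda\le1$ and $\lambda(E)\to0$ as $E\to\infty$. For $0\le\beta\le1$, $\eta_{\pm\beta}\le\eta_0^{1-\beta}(E\pm J)^\beta$.
\item[\rm(iv)] For $0<|\beta|<1$, there is a function $\lambda_\beta(\phi)\le1$, tending to $0$ as $\phi\to\infty$, such that
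\[
H_\beta:=e^{-{\rm sgn}(\beta)\chi}\big(pf_\beta+\rho|g_\beta|\big)\le4\lambda_\beta(\phi)\,(\rho p+np\cosh\chi).
\]
\item[\rm(v)] $\C_L$ is convex, and $\eta_\beta\le e^{|\beta|L}\eta_0$ on $\C_L$. Conversely, if $\zeta\ge0$, $U(r)\in\C_*$, and $\int\zeta\eta_\beta(U)\dd r\le Ce^{|\beta|L}$ for all $|\beta|\ge1$, then $U\in\C_L$ a.e. on $\{\zeta>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (i) follows from $|v_\beta|<u_\beta$ and $c\le c_1<1$.

The ratio $y_\beta=v_\beta/u_\beta\in(-1,1)$ solves $y_\beta'=\beta(1-y_\beta^2)-2\sigma y_\beta$. For $\beta<\hat\beta$, the difference $z=y_{\hat\beta}-y_\beta$ satisfies
\begin{equation}\label{ric}
z'+\big(\beta(y_\beta+y_{\hat\beta})+2\sigma\big)z=(\hat\beta-\beta)(1-y_{\hat\beta}^2),\qquad z(0)=0 .
\end{equation}
Thus $y_\beta$ increases with $\beta$. Since $y_0=0$ and $y_{\pm1}=\pm p/(c\rho)$, we obtain (ii).

Next, $n\le\rho$ and $\rho\cosh^2\chi\le E$ give $\eta_0\le\sqrt{\rho E}$. As $\eta_0$ is concave and even in $J$, we have $\eta_0(E,J)\le\eta_0(E,0)=\lambda(E)E$, where $\lambda(E)$ is the value of $n/\rho$ at $\rho=E$. By \eqref{K}, $\beta\mapsto\eta_\beta$ is the Laplace transform of a positive measure, so H\"older's inequality completes the proof of (iii).

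For (iv), we may assume $\beta\in(0,1)$ by symmetry. Put $\lambda_\beta=u_\beta/u_1^\beta$, which is at most $1$ by Jensen's inequality. By (ii) and $u_1=\rho/n$,
\[
H_\beta\le2np\,u_\beta e^{(1-\beta)|\chi|}=2\lambda_\beta(\rho p)^\beta(npe^{|\chi|})^{1-\beta},
\]
which gives the stated bound. By \eqref{large}, $y_1\ge C^{-1}$ for $\phi\ge1$, and $\int_1^\infty\sigma=\infty$. The equation for $y_1$ then shows that $\int_1^\infty(1-y_1^2)=\infty$. Integrating \eqref{ric} with $\hat\beta=1$ and using the boundedness of $\sigma$, we find $\int_1^\infty z=\infty$. Since $(\log\lambda_\beta)'=-\beta z$, it follows that $\lambda_\beta\to0$.

The upper bound in (v) is clear from \eqref{K}. For $\beta>0$ and $0<\delta<\phi$, formula \eqref{duh} gives $(u_\beta+v_\beta)(\phi)\ge e^{\beta(\phi-2\delta)}\sqrt{Z(\delta)/Z(\phi)}$. Therefore $\beta^{-1}\log\eta_{\pm\beta}\to\phi\pm\chi$ as $\beta\to\infty$. The converse statement now follows from Fatou's lemma, and the convexity of $\C_L$ follows from that of $\eta_{\pm\beta}$.
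\end{proof}

We also need the behavior of $K_\phi$ at the endpoints of its support. Set
\[
Q(\xi,\phi)=\int e^{i\xi x}K_\phi({\rm d}x),\qquad\ell=\min\{\phi,1\},
\]
and fix $\vartheta$ with $0<\vartheta<\min\{1,a-1\}$. The next lemma, a counterpart of the kernel expansions in \cite{CL,CS}, is proved in Appendix A.

\begin{lemma}\label{lem:exp}
Uniformly for $\phi>0$ and $|\xi|\ge1/\ell$,
\begin{equation}\label{exp}
Q=\big(\alpha_0(i\xi)^{-a}+\alpha_1(i\xi)^{-a-1}\big)e^{i\xi\phi}+\alpha_2(-i\xi)^{-a-1}e^{-i\xi\phi}+O(|\ell\xi|^{-a-2}).
\end{equation}
The coefficients $\alpha_k(\phi)$ are real and satisfy
\[
0<\alpha_0\le C\ell^{-a},\qquad \alpha_2=\tfrac12\sigma\alpha_0>0,\qquad |\alpha_1|+\alpha_2\le C\ell^{-a-1}.
\]
\end{lemma}

\begin{lemma}\label{lem:edge}
$K_\phi$ has a density $K_\phi(x)$, which is continuous in $(\phi,x)$ and positive for $|x|<\phi$. Moreover,
\begin{equation}\label{edge}
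K_\phi(x)\le\frac C\ell\min\Big\{1,\ \Big|\frac{x-\phi}\ell\Big|^{\vartheta},\ \Big|\frac{x+\phi}\ell\Big|^{1+\vartheta}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{exp} and $|Q|\le1$,
\begin{equation}\label{Qdec}
|Q|\le C(1+\ell|\xi|)^{-a}.
\end{equation}
Hence $K_\phi$ has a jointly continuous density, bounded by $C/\ell$, with $\vartheta$-H\"older seminorm at most $C\ell^{-1-\vartheta}$. Since $K_\phi(\phi)=0$, the first two bounds in \eqref{edge} follow.

The function $k(x)=\alpha_0\Gamma(a)^{-1}(\phi-x)_+^{a-1}e^{-(\phi-x)/\ell}$ has Fourier transform $\alpha_0e^{i\xi\phi}(\ell^{-1}+i\xi)^{-a}$, which differs from $Q$ by $O((1+\ell|\xi|)^{-a-1})$. Thus $\partial_x(K_\phi-k)$ has $\vartheta$-H\"older seminorm at most $C\ell^{-2-\vartheta}$. The same is true of $\partial_xk$ on $\{x\le0\}$. As $K_\phi=0$ for $x\le-\phi$, the third bound holds for $x\le0$. For $x>0$, it follows from the first.

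Finally, \eqref{duh} means that, for $0<\delta<\phi$,
\[
\sqrt{Z(\phi)}K_\phi(x)=\sqrt{Z(\delta)}K_\delta(x-\phi+\delta)+\int_\delta^\phi\sigma(y)\sqrt{Z(y)}K_y(\phi-y-x)\dd y .
\]
Choose $x_0\in(-\delta,\delta)$ with $K_\delta(x_0)>0$. The first term shows that $K_y(x_0+y-\delta)>0$ for all $y>\delta$. Hence the integrand is positive at $y=\frac12(\phi-x+\delta-x_0)$. If $|x|<\phi$ and $\delta$ is small, this point lies in $(\delta,\phi)$, so that $K_\phi(x)>0$.
\end{proof}

\section{Construction and Uniform Estimates of Approximate Solutions}

We begin by computing $\Sigma[\eta_\beta]$, omitting the index $\beta$. We have
\begin{equation}\label{dets}
Eq-J\eta=\rho g\cosh\chi-pf\sinh\chi,\qquad S\eta-Jq=pf\cosh\chi-\rho g\sinh\chi .
\end{equation}
By \eqref{grad}, the quantity $\Delta:=q-\nabla\eta\cdot F$ is given by
\[
(\rho+p)\Delta=(pf-\beta\rho g)\sinh\chi+(\rho g-\beta pf)\cosh\chi,
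\]
and it satisfies
\begin{gather*}
\Delta+p\,\partial_J\eta=g(\cosh\chi-\beta\sinh\chi),\qquad 2\Delta-(\rho-p)\partial_J\eta=q-\beta\eta,\\
(\rho-p)\Delta+2\rho p\,\partial_J\eta=(Eq-J\eta)+\beta(S\eta-Jq).
\end{gather*}
From \eqref{mN},
\begin{equation}\label{hr}
(r^2AN)_r=N\big(2rA+2m-r^3(\rho-p)\big).
\end{equation}
It follows that $\Sigma[\eta_\beta]=\Sigma_{\beta,1}$, where, for $\mu\in\R$,
\begin{equation}\label{Sig}
\begin{split}
\Sigma_{\beta,\mu}:={}&\theta N\big\{m(\mu q-\beta\eta)+2rAg(\cosh\chi-\beta\sinh\chi)\big\}+\theta_rr^2AN\Delta\\
&-\theta Nr^3\big\{\mu(Eq-J\eta)+\beta(S\eta-Jq)\big\}.
\end{split}
\end{equation}
For $\mu=\pm\beta$, the last bracket equals $\beta e^{\mp\chi}(pf\pm\rho g)$.

For an approximate solution, $m$ is Lipschitz, with $m_r=r^2E$ and $m_t=-r^2hJ$. Hence
\[
r^2\big(\eta(\log A)_t+hq(\log A)_r\big)=2\theta N\big(mq-r^3(Eq-J\eta)\big).
\]
Replacing $\zeta$ by $A^{\frac{\mu-1}2}\zeta$ in \eqref{appent}, we obtain, for real $\beta$ and in the integrated sense of \eqref{appent},
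\begin{equation}\label{wt}
\big(r^2A^{\frac{\mu-1}2}\eta_\beta\big)_t+\big(r^2A^{\frac{\mu-1}2}hq_\beta\big)_r-A^{\frac{\mu-1}2}\Sigma_{\beta,\mu}\quad
\begin{cases}\ \ge0&\text{if }|\beta|\le1,\\ \ \le0&\text{if }|\beta|\ge1.\end{cases}
\end{equation}
In the region where $\theta=1$, the case $\beta=\mu=0$ is the entropy inequality \eqref{ent}. Half the difference of the two cases $\beta=\pm1$, $\mu=-1$ is equation \eqref{E4'}.

\begin{lemma}[Basic estimates]\label{lem:basic}
Every approximate solution with data $U_0^j$ satisfies
\begin{equation}\label{basic}
\int_0^\infty r^2E\dd r\le M,\qquad\int_0^\infty rNE\dd r\le1,\qquad A(t,r)\ge e^{-t/r}\min_{[r,r+t]}A_0 .
\end{equation}
Consequently, for any $d,T>0$, $A$ and $N$ have positive lower bounds on $[0,T]\times[d,\infty)$ that are independent of $j$.
\end{lemma}

\begin{proof}
The first bound is the conservation of mass. The second holds because $rNE\le AN_r\le N_r$ and $0<N\le1$.

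For the third, fix $(t_1,r_1)$ and let $m_1=m(t_1,r_1)<r_1/2$. Solve $\dot R=-(1-2m_1/R)$ backward from $R(t_1)=r_1$. Then
\[
r_1\le R(0)\le r_1+t_1,\qquad R(0)-2m_1\le e^{t_1/r_1}(r_1-2m_1).
\]
Since $m_t\le Am_r$, the function $z(t)=m_1-m(t,R(t))$ satisfies $\dot z\ge-2m_rz/R\ge-C|z|$. The resulting inequality $\dot z\ge-C|z|$ is justified for Lipschitz $m$ by mollification, as $A$ is continuous. Because $z(t_1)=0$, we must have $z(0)\le0$. Also, $A(0,\cdot)\ge A_0$. Therefore
\[
r_1A_0(R(0))\le R(0)-2m(0,R(0))\le R(0)-2m_1\le e^{t_1/r_1}r_1A(t_1,r_1).
\]

The last assertion follows, since $A\ge1-2M/r$ and $-\log N(t,r)\le2M/\inf_{y\ge r}yA(t,y)$.
\end{proof}

\begin{lemma}[Pointwise bounds]\label{lem:sup}
Let $U$ be an approximate solution on $[0,T]$ such that $U(0)\in\C_L$ on $[r_1,r_2]\subset(0,\infty)$. Let $A_*$ be the minimum of $A$ on $[0,T]\times[r_1,r_2]$. Then, for every $t\le T$ and a.e. $r\in(r_1+t,r_2-t)$,
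\[
U(t,r)\in\C_{L+Ct+\frac12|\log A_*|},
\]
where $C$ depends only on $r_1$ and $\sup_{[r_1,r_2]}|\theta_r|$. If $(r_1,r_2)=I_j$, this holds for a.e. $r\in I_j$.
\end{lemma}

\begin{proof}
Take $\mu=\beta$ with $|\beta|\ge1$. By Lemma \ref{lem:real}(ii), $\beta(pf_\beta+\rho g_\beta)\ge0$, so the second line of \eqref{Sig} is nonpositive. By Lemma \ref{lem:real}(i) and $2m<r$, the first line is at most $C|\beta|r^2\eta_\beta$.

Use $\zeta=(\min\{r-r_1,r_2-r\}-t)_+$ in \eqref{wt}, or $\zeta=1$ for the last assertion. Since $|hq_\beta|\le\eta_\beta$, the terms containing derivatives of $\zeta$ are nonpositive. Gronwall's inequality gives
\[
\int\zeta r^2\eta_\beta\dd r\,\Big|_{t}\le A_*^{-\frac{|\beta|+1}2}e^{|\beta|(L+Ct)}\int\zeta r^2\eta_0\dd r\,\Big|_{t=0}.
\]
We conclude by Lemma \ref{lem:real}(v).
\end{proof}

The next proof uses Theorem \ref{thm:cc}, which depends only on \S3.

\begin{lemma}[Existence]\label{lem:ex}
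For each $j$, there is an approximate solution with data $U_0^j$, defined for all $t\ge0$.
\end{lemma}

\begin{proof}
Approximate solutions on consecutive time intervals can be joined, because \eqref{appent} holds at every time. By Lemmas \ref{lem:basic} and \ref{lem:sup}, it thus suffices to solve the problem for data $\tilde U\in\C_L$ with $A\ge A_*>0$ on $I=I_j$, up to a time $T_0=T_0(j,L,A_*)>0$. This takes three steps, in which constants may depend on $(j,L,A_*)$.

\smallskip
1. \emph{Viscous solutions.} Identify the endpoints of $I$, at which $\theta$ vanishes to infinite order. On the resulting circle, consider
\begin{equation}\label{visc}
U_t+(hF(U))_r=-\frac2rhF(U)+\frac\theta{r^2}(0,G)+\ve U_{rr},
\end{equation}
with the integrals in \eqref{mN} restricted to $I$. As data, take $(1-\ve)\tilde U_\ve+\ve U_*$, where $\tilde U_\ve$ is a mollification of $\tilde U$ and $U_*\in\C_L\setminus\{0\}$ is fixed. These data lie in $\C_L\setminus\{0\}$ and have $A\ge\frac34A_*$ for small $\ve$.

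The nonlinear terms are locally Lipschitz for the supremum norm on the open set $\{U\in\C^\circ,\,A>0\}$. Duhamel's formula and parabolic regularity therefore give a classical solution, which continues as long as $U$ stays in a compact subset of $\C^\circ$ and $A$ stays away from $0$. It satisfies
\begin{equation}\label{viscent}
\eta_t+(hq)_r=r^{-2}\Sigma[\eta]-\tfrac2rhq+\ve\eta_{rr}-\ve\nabla^2\eta(U_r,U_r).
\end{equation}

Suppose that $U\in\C_{L+1}$ and $A\ge\frac12A_*$ up to a time $t\le1$. Then \eqref{Sig} and \eqref{viscent} give $\frac{\rm d}{{\rm d}t}\int\eta_\beta\le C|\beta|\int\eta_\beta$ for $|\beta|\ge1$. Hence $U(t)\in\C_{L+Ct}$ by Lemma \ref{lem:real}(v). Pairing Duhamel's formula for $E$ with the $BV$ function $y^2\mathbf 1_{\{y<r\}}$ gives $|m(t,r)-m(0,r)|\le C\sqrt t$. Both assumed bounds thus persist up to a time $T_0$ independent of $\ve$.

By \eqref{alg}, each of the functions $w=E\pm J$ solves
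\begin{equation}\label{lin}
w_t+(b_1w)_r=b_2w+\ve w_{rr}\qquad\text{with }|b_1|+|b_2|\le C .
\end{equation}
The fundamental solution of such an equation is bounded below by a positive multiple of a Gaussian kernel \cite{Ar}. Hence $w$ has a positive lower bound depending on $\ve$, and the solution $U^\ve$ exists on $[0,T_0]$.

\smallskip
2. \emph{Compactness of the entropy dissipation.} Integrating \eqref{viscent} with $\eta=\eta_0$ gives $\ve\iint|\nabla^2\eta_0(U_r,U_r)|\le C$. By \eqref{dom}, the same bound holds for each $\eta_{i\xi}$. By strict concavity, $\ve\iint_{\{E\ge\delta\}}|U_r|^2\le C_\delta$ for every $\delta>0$.

Near the vacuum, we argue as in \cite{LPS}. Multiplying \eqref{lin} by $\min\{w,2\delta\}$ yields
\[
\ve\iint_{\{w<2\delta\}}w_r^2\le C+C\delta\iint_{\{w<2\delta\}}|w_r|,
\]
so that $\ve^2\iint_{\{E<\delta\}}|U_r|^2\le C(\ve+\delta^2)$. Hence $\ve U^\ve_r\to0$ in $L^2$. Since $\nabla\eta_{i\xi}$ is bounded on $\C_{L+1}\setminus\{0\}$ by \eqref{grad}, we have $\ve\partial_r^2\eta_{i\xi}(U^\ve)\to0$ in $H^{-1}$.

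Murat's lemma (see \cite{Ta}) states that a sequence bounded in $W^{-1,\infty}$ is compact in $H^{-1}_{\rm loc}$ if it is the sum of a sequence compact in $H^{-1}$ and a bounded sequence of measures. Thus the left-hand side of \eqref{viscent} is compact in $H^{-1}_{\rm loc}$ for $\eta=\eta_{i\xi}$.

\smallskip
3. \emph{The limit $\ve\to0$.} The functions $h^\ve_r$ are uniformly bounded, and $h^\ve$ is uniformly positive on compact subsets of $(0,T_0)\times I$. By Theorem \ref{thm:cc}(B), a subsequence of $U^\ve$ converges a.e. to some $U\in\C_{L+1}$. By \eqref{visc}, it also converges weakly at each time, and $U$ is weakly continuous in $t$. The functions $m^\ve$, $N^\ve$, and $\Sigma[\eta]$ converge boundedly a.e.

We can now pass to the limit in \eqref{viscent} for convex $\eta$, using weak lower semicontinuity at time $t$. This gives \eqref{appent} for smooth $\zeta$ vanishing near $\partial I$. The general case follows by approximation, since $h\le C\,{\rm dist}(r,\partial I)$.
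\end{proof}

\begin{lemma}[Higher integrability and entropy dissipation]\label{lem:int}
The solutions of Lemma {\rm\ref{lem:ex}} satisfy \eqref{high} and \eqref{meas}.
\end{lemma}

\begin{proof}
Let $j$ be so large that $\theta=1$ on $[\frac d2,2D]$. Choose nonnegative $\zeta_0,\zeta_1\in C_c^\infty((\frac d2,2D))$ with $\zeta_0=1$ on $[d,D]$ and $\zeta_1=1$ on ${\rm supp}\,\zeta_0$. Set
\[
\Psi(t,r)=\int_0^r\zeta_1(y)\frac{yJ}A\dd y .
\]
By Lemma \ref{lem:basic} and \eqref{E4'}, we have $|\Psi|\le C_*$ and $\Psi_t=-\zeta_1rNS+O(1)$, uniformly in $j$. For each $j$, $\Psi$ is Lipschitz. For any pair $(\eta,q)$, on ${\rm supp}\,\zeta_0$,
\begin{equation}\label{Psi}
-(\eta\Psi_t+hq\Psi_r)=rN(S\eta-Jq)+O(|\eta|).
\end{equation}
The determinant $S\eta-Jq$ equals $\rho p$ for $(\eta,q)=(E,J)$, and $np\cosh\chi$ for $(\eta,q)=X_0$. Use the test function $\zeta_0(C_*-\Psi)\ge0$ in the first equation of \eqref{app}, and in \eqref{wt} with $\beta=\mu=0$. In both cases the determinant term in \eqref{Psi} is bounded above by the remaining terms, and these are controlled by $\int r^2E\dd r\le M$. This proves \eqref{high}.

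By \eqref{dom}, \eqref{dets}, \eqref{Sig}, and $\rho\le C(1+p)$, on $[d,D]$ we have
\[
|\Sigma[\eta_{i\xi}]|\le C_\xi(1+\rho)\,n\cosh\chi\le C_\xi(E+np\cosh\chi),
\]
which is bounded in $L^1$. Let $\eta$ be one of the convex entropies
\[
-\eta_0,\qquad{\rm Re}\,\eta_{i\xi}-(1+\xi^2)\eta_0,\qquad{\rm Im}\,\eta_{i\xi}-(1+\xi^2)\eta_0 .
\]
Then $(r^2\eta)_t+(r^2hq)_r-\Sigma[\eta]$ is a nonpositive measure. Since $|\eta|+|q|\le C_\xi E$ and $(d,D)$ is arbitrary, testing with a cut-off function bounds its mass uniformly. This proves \eqref{meas}.
\end{proof}

\section{Compensated Compactness at Finite Energy}

\begin{theorem}\label{thm:cc}
Let $\Omega\subset\R^2$ be bounded and open. Let $h^j:\Omega\to[h_*,1]$ with $h_*>0$, and let each $U^j:\Omega\to\C_*$ be bounded and measurable. Assume one of the following.
\begin{enumerate}
\item[\rm(A)] $E^j+(\rho^j)^2+|h^j_r|$ is bounded in $L^1(\Omega)$, and \eqref{meas} holds on $\Omega$ for each $\xi\in\R$.
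\item[\rm(B)] All $U^j$ take values in one set $\C_L$, $h^j_r$ is bounded in $L^\infty(\Omega)$, and the distributions in \eqref{meas} are compact in $H^{-1}_{\rm loc}(\Omega)$ for each $\xi\in\R$.
\end{enumerate}
Then there are a subsequence and a function $U:\Omega\to\C_*$ such that $U^j\to U$ a.e. on $\{U\ne0\}$, and
\begin{equation}\label{conv}
\Gamma(U^j)\to\Gamma(U)\ \text{ in measure on $\Omega$, for every $\Gamma\in C(\C)$ vanishing on $\partial\C$.}
\end{equation}
In case {\rm(B)}, the subsequence can be chosen to converge a.e. on $\Omega$.
\end{theorem}

The proof rests on two lemmas. The first is a div-curl lemma in $L^1$, in which a sign condition replaces square integrability. Its blow-up argument is modeled on M\"uller's analysis of the distributional determinant \cite{Mu}.

\begin{lemma}\label{lem:dc}
For $k=1,2$, let $V_k^j\in L^\infty(\Omega;\R^2)$ have nonnegative first components, and let ${\rm div}_{t,r}V_k^j$ be a bounded sequence of measures. If $V_k^j\rightharpoonup V_k$ and $V_1^j\wedge V_2^j\rightharpoonup W$ weakly in $L^1(\Omega)$, then $W=V_1\wedge V_2$ a.e.
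\end{lemma}

\begin{proof}
The statement is local. After mollifying each $V_k^j$ at a sufficiently small scale, we may assume that the fields are smooth. Let $\mathbb B$ be the unit disk, and fix $\zeta\in C_c^\infty(\mathbb B)$ with $\zeta\ge0$ and $\iint\zeta^2=1$. For $V=(\eta,q)$, define
\[
\Phi[V](t,r)=\frac12\int{\rm sgn}(r-y)(\zeta\eta)(t,y)\dd y .
\]
For smooth $V$, we have $\Phi_r=\zeta\eta$ and $\Phi_t=-\zeta q+\frac12{\rm sgn}*_r{\rm div}(\zeta V)$. Integration by parts gives
\begin{equation}\label{id}
\iint\zeta^2\,V\wedge\tilde V=\iint\big\{\Phi[\tilde V]\,{\rm div}(\zeta V)-\Phi[V]\,{\rm div}(\zeta\tilde V)\big\}.
\end{equation}
If $\eta\ge0$, then also $\|\Phi[V]\|_\infty\le\sup_t\int\zeta\eta\dd r\le\|{\rm div}(\zeta V)\|_1$.

Along a subsequence, $\sum_k(|V_k^j|+|{\rm div}\,V_k^j|)$ converges weakly to a finite measure $\pi$. Almost every $z_0\in\Omega$ is a Lebesgue point of $(V_1,V_2,W)$ at which $\pi(z_0+\delta\overline{\mathbb B})\le C\delta^2$ for small $\delta$. Fix such a point, and put $V_k^{j,\delta}(z)=V_k^j(z_0+\delta z)$. Define $V_k^\delta$ and $W^\delta$ in the same way. Then
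\[
\limsup_{j\to\infty}\|V_k^{j,\delta}\|_{L^1(\mathbb B)}\le C,\qquad\limsup_{j\to\infty}\|{\rm div}\,V_k^{j,\delta}\|_{L^1(\mathbb B)}\le C\delta .
\]
Thus, for large $j$, $\Phi[V_k^{j,\delta}]$ is bounded in $L^\infty\cap W^{1,1}(\mathbb B)$ by a constant independent of $\delta$. It therefore converges boundedly in measure to $\Phi[V_k^\delta]$. Letting $j\to\infty$ in \eqref{id}, we obtain
\[
\Big|\iint\zeta^2W^\delta-\iint\big(\Phi[V_2^\delta]V_1^\delta-\Phi[V_1^\delta]V_2^\delta\big)\cdot\nabla\zeta\Big|\le C\delta .
\]
As $\delta\to0$, $(V_k^\delta,W^\delta)\to(V_k,W)(z_0)$ in $L^1(\mathbb B)$, while $\Phi[V_k^\delta]$ remains bounded. Comparison with \eqref{id} for constant fields gives $W(z_0)=(V_1\wedge V_2)(z_0)$.
\end{proof}

The second lemma reduces the Young measure. We use the three-term identity of Lions-Perthame-Souganidis \cite{LPS} and Chen-LeFloch \cite{CL}, and a final step of the kind used for unbounded Newtonian flows in \cite{LW,SS,CHLWW}. The singular products in those works are replaced here by $L^2$ estimates for a single frequency band.

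\begin{lemma}\label{lem:red}
Let $\nu$ be a probability measure on $\C$, with average $\langle\cdot\rangle$, such that $\langle E+n^2\rangle<\infty$ and
\begin{equation}\label{comm}
\langle X_{i\xi}\wedge X_{i\tilde\xi}\rangle=\langle X_{i\xi}\rangle\wedge\langle X_{i\tilde\xi}\rangle\qquad\text{for all }\xi,\tilde\xi\in\R .
\end{equation}
Then either $\nu(\partial\C)=1$ or $\nu$ is a Dirac mass in $\C^\circ$.
\end{lemma}

\begin{proof}
There are four steps. We write $x=s-\chi$, $K=K_\phi$, and $\mathbf l_\pm=\e_0\pm c\,\e_1$, so that $\mathbf l_-\wedge\mathbf l_+=2c$. All pairs below vanish on $\partial\C$.

\smallskip
1. \emph{The three-term identity.} By \eqref{K}, $X_\beta=\int e^{\beta s}X(s)\dd s$, where
\[
X(s)=(\eta(s),q(s))=\frac n2\big(K(x)\,\mathbf l_++K(-x)\,\mathbf l_-\big).
\]
Fix a nonzero real function $\Theta\in C_c^\infty((1,2))$. For $0<\tau\le1$, define
\begin{align*}
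Y(x)&=\frac1{2\pi}\int\Theta(\tau\xi)\xi^ae^{-i\xi x}Q(\xi,\phi)\dd\xi,\\
\Y(s)&=\frac1{2\pi}\int\Theta(\tau\xi)\xi^ae^{-i\xi s}X_{i\xi}\dd\xi=\frac n2\big(Y(x)\,\mathbf l_++\overline{Y(-x)}\,\mathbf l_-\big).
\end{align*}
By \eqref{Qdec} and Plancherel's theorem,
\begin{equation}\label{Y2}
\|Y\|_2\le C\ell^{-a}\tau^{-1/2}.
\end{equation}

We claim that, for every $R>0$,
\begin{equation}\label{loc}
\sup_{|s|\le R}|X(s)|+\tau^{1/2}\|\Y\|_{L^2(-R,R)}\le C_R(1+E).
\end{equation}
If $\phi\ge1$ or $|\chi|\le R+2$, then $n\ell^{-a}\cosh\chi\le C_R(1+E)$, since $a>1$. In this case \eqref{loc} follows from \eqref{edge} and \eqref{Y2}. Otherwise, $|x|\ge\phi+1$ for $|s|\le R$, so that $X(s)=0$. Moreover, $Y$ is the convolution of the probability density $K$ with $\tau^{-a-1}\psi(\cdot/\tau)$ for a fixed Schwartz function $\psi$. Hence $|Y(\pm x)|\le C$ and $|\Y(s)|\le Cn\cosh\chi\le CE$. This proves \eqref{loc}.

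The wedge products contain no Lorentz factor. In particular, $|X(s)\wedge X(\tilde s)|\le Ccn^2\ell^{-2}$, and
\begin{equation}\label{wedge}
\Y\wedge\overline\Y=-icn^2\,{\rm Im}\big(Y(x)Y(-x)\big),\qquad
\Y\wedge X=\frac{cn^2}2\big(\overline{Y(-x)}K(x)-Y(x)K(-x)\big).
\end{equation}
Since $cn^2\simeq\phi^{4a-1}$ for $\phi\le1$, and $\vartheta<a-1$,
\begin{equation}\label{wts}
cn^2\big(\ell^{-2}+\ell^{-2a-1}+\ell^{-a-2-\vartheta}\big)\le C(1+n^2).
\end{equation}

By Fubini's theorem, \eqref{comm} extends to $\Y(s)$, $\overline\Y(s)$, and the mollifications of $X(s)$ in $s$. By dominated convergence, it extends to $X(s)$ itself. Any three vectors in $\mathbb C^2$ satisfy $V_1(V_2\wedge V_3)+V_2(V_3\wedge V_1)+V_3(V_1\wedge V_2)=0$. Applying this to $\langle X(s)\rangle$, $\langle\Y(s)\rangle$, and $\langle\overline\Y(s)\rangle$ gives
\begin{equation}\label{three}
\big|\bar\eta(s)\langle\Y\wedge\overline\Y\rangle(s)\big|\le2\,|\langle\Y\rangle(s)|\,|\langle\Y\wedge X\rangle(s)|,\qquad\bar\eta(s):=\langle\eta(s)\rangle .
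\end{equation}
The function $\bar\eta$ is nonnegative and continuous.

\smallskip
2. \emph{The right-hand side of \eqref{three}.} Define the Schwartz functions
\[
\omega^k(x)=\frac1{2\pi}\int\xi^{-k}\Theta(\xi)e^{-i\xi x}\dd\xi\quad(k=0,1),\qquad\omega^k_\tau=\tau^{-1}\omega^k(\cdot/\tau).
\]
For $\tau\le\ell$, Lemma \ref{lem:exp} gives
\begin{equation}\label{Yexp}
Y(x)=e^{-\frac{i\pi a}2}\big(\alpha_0\omega^0_\tau-i\tau\alpha_1\omega_\tau^1\big)(x-\phi)+ie^{\frac{i\pi a}2}\tau\alpha_2\,\omega^1_\tau(x+\phi)+\mathcal R(x),
\end{equation}
where $\|\mathcal R\|_2\le C\ell^{-a}\tau^{-1/2}(\tau/\ell)^2$. By \eqref{edge}, $K(-x)$ vanishes to order $1+\vartheta$ at $x=\phi$ and to order $\vartheta$ at $x=-\phi$. The term of \eqref{Yexp} centered at $-\phi$ carries an extra factor $\tau/\ell$. Therefore
\[
\|Y(x)K(-x)\|_2\le C\ell^{-a-1}\tau^{-1/2}(\tau/\ell)^{1+\vartheta}.
\]
For $\tau>\ell$, the same bound follows from \eqref{Y2}. By \eqref{wedge} and \eqref{wts}, $\|\Y\wedge X\|_{L^2({\rm d}s)}\le C(1+n^2)\tau^{\frac12+\vartheta}$. In view of \eqref{loc}, the integral of the right-hand side of \eqref{three} over $(-R,R)$ is $O(\tau^\vartheta)$.

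\smallskip
3. \emph{The left-hand side of \eqref{three}.} Let $\varpi(x)=\omega^0(x)\omega^1(-x)$ and $\varpi_\tau=\tau^{-1}\varpi(\cdot/\tau)$. Then
\[
\int\varpi\dd x=\frac1{2\pi}\int\frac{\Theta(\xi)^2}\xi\dd\xi>0 .
\]
For $\tau\le\ell$, multiplying out \eqref{Yexp} gives
\[
\big\|Y(x)Y(-x)-i\alpha_0\alpha_2\big(\varpi_\tau(x-\phi)+\varpi_\tau(-x-\phi)\big)\big\|_1\le C\ell^{-2a}\tau^{-1}(\tau/\ell)^2 .
\]
Indeed, each omitted product contains $\mathcal R$, or two factors of relative size $\tau/\ell$, or two Schwartz bumps of width $\tau$ whose centers are $2\phi$ apart. For a fixed state in $\C^\circ$, it follows that ${\rm Im}(Y(x)Y(-x))$ converges weakly, as $\tau\to0$, to $\alpha_0\alpha_2(\int\varpi)(\delta_\phi+\delta_{-\phi})$.

Its $L^1$ norm is at most $C\ell^{-2a-1}$, and by \eqref{Y2} this also holds for $\tau>\ell$. Thus \eqref{wts} permits dominated convergence with respect to $\nu$. Together with Step 2, this yields
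\[
\Big\langle\mathbf 1_{\C^\circ}\,cn^2\alpha_0\alpha_2\sum_\pm(\zeta\bar\eta)(\chi\pm\phi)\Big\rangle=0\qquad\text{for all nonnegative }\zeta\in C_c(\R).
\]

\smallskip
4. \emph{Conclusion.} Suppose that $\mathcal S={\rm supp}\,\nu\cap\C^\circ$ is not empty. Associate with each point of $\mathcal S$ the interval $(\chi-\phi,\chi+\phi)$. By Step 3 and $\alpha_0\alpha_2>0$, $\bar\eta$ vanishes at the endpoints of every such interval. By Lemma \ref{lem:edge}, $\bar\eta$ is positive inside it. Hence distinct points of $\mathcal S$ have disjoint intervals.

Fix $U_*\in\mathcal S$ and let $\nu_*=\nu(\{U_*\})$. For $s,\tilde s$ in the interval of $U_*$, only $U_*$ contributes to the averages. Thus $\nu_*>0$, and the commutation relation reads $(\nu_*-\nu_*^2)X(s)\wedge X(\tilde s)=0$ at $U_*$. This wedge product is not identically zero, since $X_{-1}\wedge X_1=2\rho p>0$. Therefore $\nu_*=1$.
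\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:cc}}]
The sequence $(h^j,U^j)$ is bounded in $L^1$. By \cite{Ba}, a subsequence generates a family of probability measures $\hat\nu_{t,r}$ on $[h_*,1]\times\C$, which represents the weak $L^1$ limit of every equi-integrable sequence of continuous functions of $(h^j,U^j)$. By lower semicontinuity, $\langle\hat\nu,E+\rho^2\rangle<\infty$ a.e.

We have $|X_{i\xi}|\le C\eta_0$ and $|X_{i\xi}\wedge X_{i\tilde\xi}|\le2n^2$. By Lemma \ref{lem:real}(iii), and since $n/\rho\to0$ at high density, these functions are continuous on $\C$ and equi-integrable along the sequence. Consider the fields $(\eta_{i\xi},h^jq_{i\xi})(U^j)$ and $(0,h^j)$. In case (A), they are linear combinations of fields covered by Lemma \ref{lem:dc}, because $|\eta_{i\xi}|\le\eta_0$. In case (B), they are bounded in $L^2$ with divergences compact in $H^{-1}_{\rm loc}$, so the classical div-curl lemma \cite{Ta} applies. In either case, their wedge products commute with the weak limit.

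Let $\bar h=\langle\hat\nu,h\rangle$, and let $(\eta,q)$, $(\tilde\eta,\tilde q)$ be two of the pairs $X_{i\xi}$. We have shown that, a.e.,
\[
\langle\hat\nu,h\eta\rangle=\bar h\langle\hat\nu,\eta\rangle,\qquad
\langle\hat\nu,h(\eta\tilde q-\tilde\eta q)\rangle=\langle\hat\nu,\eta\rangle\langle\hat\nu,h\tilde q\rangle-\langle\hat\nu,\tilde\eta\rangle\langle\hat\nu,hq\rangle .
\]
Hence the probability measure $\nu$ defined by $\langle\nu,\Gamma\rangle=\bar h^{-1}\langle\hat\nu,h\Gamma(U)\rangle$ satisfies \eqref{comm} a.e., first for rational frequencies and then for all frequencies by continuity.

The measure $\nu$ has the same null sets as the $U$-marginal of $\hat\nu$. By Lemma \ref{lem:red}, this marginal is either a Dirac mass at a point $U(t,r)\in\C^\circ$, or is carried by $\partial\C$. In the latter case, set $U(t,r)=0$. A sequence whose Young measure is a Dirac mass converges in measure, and the conclusions follow. For the last assertion, note that $\C_L\cap\partial\C=\{0\}$.
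\end{proof}

\section{Proof of the Main Theorems}

Part I of Theorem \ref{thm:2} consists of Lemmas \ref{lem:ex} and \ref{lem:int}. We now prove Part II, and with it Theorem \ref{thm:1}, in six steps. Fix $\Lambda\in C_c^\infty(\R;[0,1])$ with $\Lambda(0)=1$, and put $\Lambda_k(r)=\Lambda(k^{-1}\log r)$. Then
\begin{equation}\label{cut}
\Lambda_k\to1\ \text{ pointwise on }(0,\infty),\qquad|r\,\partial_r\Lambda_k|\le C/k .
\end{equation}

\smallskip
1. \emph{A candidate for the limit.} By Lemmas \ref{lem:basic} and \ref{lem:int}, together with \eqref{large} and \eqref{hr}, Theorem \ref{thm:cc}(A) applies on each rectangle $(0,T)\times(d,D)$. A diagonal argument gives $U:\R^2_+\to\C_*$ such that $U^j\to U$ a.e. on $\{U\ne0\}$ and \eqref{conv} holds locally. By Fatou's lemma, $U$ satisfies \eqref{high}, and $\int r^2E\dd r\le M$ for a.e. $t$.

The functions $m^j$ are bounded in $W^{1,1}_{\rm loc}$. We may therefore assume that $m^j\to\bar m$ a.e. and $N^j\rightharpoonup\bar N$ weakly-$*$ in $L^\infty$. Define $\bar A$ and $\bar G$ from $(U,\bar m,\bar N)$. Mass may still have been lost on $\{U=0\}$, so we do not yet know that $(\bar m,\bar N)$ is given by \eqref{mN}. However, $\min\{E^j,E\}\to E$ in $L^1_{\rm loc}$, so \eqref{basic} implies
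\begin{equation}\label{flux}
\int_0^T\!\!\int_0^\infty r\bar NE\dd r\dd t\le T .
\end{equation}

\smallskip
2. \emph{One-sided balance laws.} Let $0<|\beta|<1$ and $\mu=|\beta|$. Where $\theta=1$,
\[
\Sigma_{\beta,|\beta|}=N\big\{m(|\beta|q_\beta-\beta\eta_\beta)+2rAg_\beta(\cosh\chi-\beta\sinh\chi)-\beta r^3H_\beta\big\}.
\]
By Lemma \ref{lem:real}, the functions $\eta_\beta$, $q_\beta$, $g_\beta\cosh\chi$, $g_\beta\sinh\chi$, and $H_\beta$ extend continuously by $0$ to $\partial\C$. They are also locally equi-integrable along $U^j$. For the first four, this is because they are $o(E)$ as $E\to\infty$. For $H_\beta$, the integral over $\{\phi^j>L\}$ is uniformly small for large $L$, by Lemma \ref{lem:real}(iv) and \eqref{high}, while $H_\beta\le C_L(1+\sqrt E)$ on $\{\phi\le L\}$.

By \eqref{conv}, all five functions converge strongly in $L^1_{\rm loc}(\R^2_+)$. Since $N^j$ enters linearly, \eqref{wt} holds for $(U,\bar m,\bar N)$, with initial data $U_0$ and nonnegative test functions in $C^1_c(\R^2_+)$.

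Now let $\beta\to\pm1$. The five functions are dominated by $C(E+\rho p+np\cosh\chi)$, uniformly in $\beta$. They converge pointwise because $U\in\C_*$, and $H_\beta\to2\rho p$. Hence, for nonnegative $\zeta\in C_c^1(\R^2_+)$,
\begin{equation}\label{Ipm}
\begin{split}
\mathcal I_\pm(\zeta):={}&\iint\big\{r^2(E\pm J)\zeta_t+r^2\bar A\bar N(J\pm S)\zeta_r\pm\bar G\zeta\big\}\dd r\dd t\\
&+\int r^2(E_0\pm J_0)\,\zeta(0,r)\dd r\le0 .
\end{split}
\end{equation}

\smallskip
3. \emph{No mass is lost.} Add the two inequalities \eqref{Ipm} with $\zeta=(T-t)_+\Lambda_k(r)$. The sources cancel, and \eqref{cut}--\eqref{flux} give
\[
\int_0^T\!\!\int r^2E\Lambda_k\dd r\dd t\ge T\int r^2E_0\Lambda_k\dd r-\frac{CT^2}k .
\]
Letting $k\to\infty$, we conclude that $\int r^2E\dd r=M$ for a.e. $t$. Since $\int r^2E^j\dd r\le M$, dominated convergence gives
\[
\int_0^T\!\!\int r^2|E^j-E|\dd r\dd t\le2\int_0^T\!\!\int r^2(E-E^j)_+\dd r\dd t\longrightarrow0 .
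\]
The quantities $|J^j|$, $S^j$, $p^j$, and $\eta_0(U^j)$ are bounded by $E^j$, so they converge in the same space. By the lower bound for $A^j$, we now have $\bar m=m$, $\bar N=N$, and $N^j\to N$ in $L^1_{\rm loc}$, with $(m,N)$ given by \eqref{mN}.

\smallskip
4. \emph{The equations, up to the center.} The first equation of \eqref{app}, the relation $m_t^j=-r^2h^jJ^j$, equation \eqref{E4'}, and inequality \eqref{ent} now pass to the limit. This gives (ii) and (iv) of Definition \ref{def:sol}. It also gives $\mathcal I_++\mathcal I_-=0$. By \eqref{Ipm}, both terms vanish, so \eqref{weak} holds for all $\zeta\in C_c^1(\R^2_+)$.

The first two terms of $G$ are bounded by $CrNE$, which is integrable by \eqref{flux}. Testing the momentum equation with $(2T-t)_+\Lambda_k$ and letting $k\to\infty$ gives
\[
\int_0^T\!\!\int_0^\infty r^3N\rho p\dd r\dd t\le C(M+T).
\]
Thus $G\in L^1((0,T)\times(0,\infty))$. For $\zeta\in C_c^1([0,\infty)^2)$, use $\zeta\Lambda_k$ in \eqref{weak}. The term containing $\partial_r\Lambda_k$ is $O(1/k)$ by \eqref{cut}--\eqref{flux}. Letting $k\to\infty$ proves (iii).

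\smallskip
5. \emph{Continuity in time.} Fix $T$ and $\delta>0$. For $\beta\in(0,1)$, average the inequalities of Step 2 for $\beta$ and $-\beta$, and test with $\Lambda_k$ on $(0,t)$. As $\beta\to1$, the averaged flux tends to $r^2ANJ$ and the averaged source tends to $0$, in $L^1((0,T)\times{\rm supp}\,\Lambda_k)$. Also, $A^{(\beta-1)/2}\to1$ uniformly on this set. Choosing first $k$ and then $\beta$, we obtain
\[
\frac12\int r^2\Lambda_k(\eta_\beta+\eta_{-\beta})\dd r\ge M-\delta\qquad\text{for a.e. }t\le T .
\]
By Lemma \ref{lem:real}(iii), $\frac12(\eta_\beta+\eta_{-\beta})\le\lambda(E)^{1-\beta}E$. Hence
\[
\int r^2E\,\big(1-\Lambda_k\lambda(E)^{1-\beta}\big)\dd r\le\delta\qquad\text{for a.e. }t\le T .
\]
The bracket is nonnegative, and it is at least $\frac12$ where $E$ is large or $\Lambda_k=0$. Thus, outside a null set of times, the functions $r^2U(t)$, $t\le T$, are uniformly integrable and tight. By \eqref{weak} and the Dunford-Pettis theorem, $U$ has a representative that is weakly continuous in $L^1(r^2{\rm d}r)$, with $U(0)=U_0$. Then $m$ is continuous, and \eqref{Alow} holds everywhere by Step 3 and \eqref{basic}. This proves (i) of Definition \ref{def:sol} and property (a).

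\smallskip
6. \emph{Properties {\rm(b)} and {\rm(c)}.} The flux in \eqref{ent} is bounded by $r^2NE$. Testing with $\Lambda_k$ and using \eqref{cut}--\eqref{flux} gives $\mathcal N(t)\ge\mathcal N(0)$ for a.e. $t$, where the value $+\infty$ is allowed. Since $n\cosh\chi\le E$, we have $\mathcal N(t)\le M\sup_rA(t,r)^{-1/2}$, which proves (b).

For (c), note that $\theta_j=1$ on $[r_1,r_2]$ for large $j$. The bound of Lemma \ref{lem:sup} is then independent of $j$ and passes to the limit. \hfill$\Box$

\appendix
\section{High-Frequency Expansion of the Entropy Kernel}

Here we prove Lemma \ref{lem:exp}. Since $Q(-\xi,\phi)=\overline{Q(\xi,\phi)}$, we may assume that $\xi\ge1$. By the proof of Lemma \ref{lem:K}, $P=\xi^a\sqrt Z\,Q$ satisfies
\[
\mathcal LP:=P'-i\xi P-\sigma\overline P=0,\qquad\lim_{\phi\to0}(\xi\phi)^{-a}P=1 .
\]
The proof has three steps.

\smallskip
1. \emph{Stability.} Put $\mathcal M(\phi)=\min\{1,\xi\phi\}^a\max\{1,\sqrt{Z(\phi)}\}$. We claim that every solution of $\mathcal LW=0$ satisfies
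\begin{equation}\label{stab}
\frac{|W(\phi)|}{\mathcal M(\phi)}\le C\frac{|W(y)|}{\mathcal M(y)}\qquad\text{for }0<y\le\phi,
\end{equation}
with $C$ independent of $\xi$. Indeed,
\[
(|W|^2)'=2\sigma\,{\rm Re}\,W^2,\qquad({\rm Im}\,W^2)'=2\xi\,{\rm Re}\,W^2 .
\]
The first identity shows that $|W|/\sqrt Z$ is nonincreasing. With $C_1=2\sup_{(0,1]}\phi\sigma$, this gives \eqref{stab} on $(0,\min\{1,C_1/\xi\}]$ and on $[1,\infty)$. On $[C_1/\xi,1]$, the function $|W|^2-\xi^{-1}\sigma\,{\rm Im}\,W^2$ is comparable to $|W|^2$, and its derivative is $-\xi^{-1}\sigma'\,{\rm Im}\,W^2$. The integral of $\xi^{-1}|\sigma'|$ over this interval is bounded, so Gronwall's inequality completes the proof of \eqref{stab}.

\smallskip
2. \emph{The model problem.} Let $\sigma_0=a/\phi$ and
\[
Q_0(z)=C_a\int_{-1}^1(1+x)^a(1-x)^{a-1}e^{izx}\dd x,
\]
with $C_a$ chosen so that $Q_0(0)=1$. Integration by parts gives $\partial_zQ_0=iQ_0+\frac az(\overline{Q_0}-Q_0)$. Hence $P_0=(\xi\phi)^aQ_0(\xi\phi)$ solves $P_0'=i\xi P_0+\sigma_0\overline{P_0}$.

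We use the endpoint expansion of Fourier integrals \cite[\S2.8]{Er}. As $z\to\infty$, a term $(1\mp x)^{b-1}$ in the expansion of the integrand at $x=\pm1$ contributes $\Gamma(b)(\pm iz)^{-b}e^{\pm iz}$. Thus, for $z\ge1$,
\begin{equation}\label{Q0}
Q_0(z)=\big(k_0(iz)^{-a}+k_1(iz)^{-a-1}\big)e^{iz}+\frac{ak_0}2(-iz)^{-a-1}e^{-iz}+O(z^{-a-2}),
\end{equation}
where $k_0=2^aC_a\Gamma(a)>0$ and $k_1\in\R$. In particular, $|P_0|\le C\min\{1,\xi\phi\}^a$.

\smallskip
3. \emph{Correction.} Define
\[
b_1=-\frac12\int_0^\phi\sigma_1(\sigma+\sigma_0)\dd y,\qquad b_2=\frac12\sigma_1'+b_1(\sigma+\sigma_0).
\]
Since $\sigma_1(0)=0$, both functions are smooth on $[0,\infty)$. By \eqref{large}, $|b_1|\le C\phi$ and $|b_2|+|b_2'|\le C(1+\phi)$. For complex functions $w_1,w_2$ of $\phi$,
\[
\mathcal L(w_1P_0+w_2\overline{P_0})=\big(w_1'+\sigma_0w_2-\sigma\overline{w_2}\big)P_0+\big(w_2'-2i\xi w_2+\sigma_0w_1-\sigma\overline{w_1}\big)\overline{P_0}.
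\]
Consequently,
\[
\tilde P:=\Big(1+\frac{ib_1}\xi\Big)P_0+\Big(\frac{i\sigma_1}{2\xi}+\frac{b_2}{2\xi^2}\Big)\overline{P_0}
\qquad\text{satisfies}\qquad
\mathcal L\tilde P=\frac{b_2'\overline{P_0}-\sigma_1b_2P_0}{2\xi^2}.
\]
Moreover, $|P-\tilde P|/\mathcal M\to|b_2(0)|/(2\xi^2)$ as $\phi\to0$. Duhamel's formula, \eqref{stab}, and the exponential growth of $Z$ give
\[
|P-\tilde P|\le\frac{C\mathcal M}{\xi^2}\Big(1+\int_0^\infty\frac{1+y}{\max\{1,\sqrt{Z(y)}\}}\dd y\Big)\le\frac{C\mathcal M}{\xi^2}.
\]

For $\xi\ell\ge1$, insert \eqref{Q0} into $\tilde P$ and divide by $\xi^a\sqrt Z$. Since $(1+\phi)/\sqrt Z\le C\ell^{-a}$, we obtain \eqref{exp} with
\[
\alpha_0=\frac{k_0}{\sqrt Z},\qquad\alpha_1=\frac{k_1\phi^{-1}-k_0b_1}{\sqrt Z},\qquad\alpha_2=\frac{k_0(\sigma_0+\sigma_1)}{2\sqrt Z}=\frac{\sigma\alpha_0}2 .
\]
These coefficients satisfy the stated bounds. \hfill$\Box$

\end{document}
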